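# Vassiliev Invariants of String Links and Plotkin's Problem on Dimension Subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goussarov and Habiro conjectured that the Vassiliev invariants of order $\le k-1$ classify string links up to $C_k$-moves. We prove this up to an explicit change of order: for every oriented surface $\Sigma$ and every number of strings, the invariants of order $<2^{26k}$ determine the $C_k$-equivalence class of a string link in $\Sigma\times[0,1]$. The same holds for homology cylinders. The proof rests on an affirmative solution of Plotkin's problem: for every group, the $2^{25c}$-th integral dimension subgroup is contained in the $(c+1)$-st term of the lower central series. In particular the dimension series and the lower central series of any group have the same intersection.

## Introduction

Goussarov [5] and Habiro [6] showed that two knots are $C_k$-equivalent exactly when no Vassiliev invariant of order $\le k-1$ distinguishes them. Taniyama and Yasuhara [18] gave a proof by band description and extended the theorem to invariants of type $(k_1,\dots,k_l)$. The result depends on the fact that knots modulo $C_k$-moves form an abelian group. String links modulo $C_k$-moves still form a group, but it is not abelian in general, and the corresponding statement is the Goussarov–Habiro conjecture [6, §6]. For string links in a ball it is known for $k\le5$ [11].

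Massuyeau [10] recognized the conjecture, and its analogue for homology cylinders, as an instance of the dimension subgroup problem. He proved a version over fields. He also showed that invariants of some sufficiently high order, depending on the surface, determine the $Y_k$-class of a homology cylinder. That argument needs finitely generated groups. It therefore applies to string links in a ball, but not in a general thickened surface.

The algebraic difficulty is an old one. The dimension subgroup $D_n(G)$ can be larger than $\gamma_n(G)$, by examples of Rips [15] and of Bartholdi and Mikhailov [1]. The quotient has bounded exponent, by a theorem of Sjogren [17]. Plotkin [14] asked whether every nilpotent group satisfies $D_n(G)=1$ for some $n$. Taking direct products shows that this is the same as asking for an $n$ that depends only on the class. See [12, Chapter 2] for the problem and for partial results. To our knowledge it has remained open.

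In this paper we solve Plotkin's problem with an explicit bound. We deduce that Vassiliev invariants of an order depending only on $k$ determine $C_k$-equivalence of string links in all thickened surfaces. We do not prove the Goussarov–Habiro conjecture with its sharp order $k-1$. At that order we show only that any failure is torsion of an explicit exponent. We have made no attempt to optimize the constants.

The idea is as follows. In a finite $p$-group of class $c$, the logarithm is a faithful polynomial coordinate on a subgroup of sufficiently high powers. We map the whole group into this subgroup, polynomially and with bounded degree, by removing the low $p$-adic digits of suitable coordinates. The removed part can be made insensitive both to the relations of the group and to a given element of order $p$. The tools are classical: Lazard's estimates for the Campbell–Hausdorff series, Jennings' basis, and the improvement of congruences by $p$-th powers. Polynomials that improve congruences are familiar from Teichmüller representatives and from the modulus amplification of Toda and of Beigel and Tarui [2].

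## 1. Definitions and Main Results

Let $G$ be a group and $I=I(G)$ the augmentation ideal of $\mathbb ZG$. The *$n$-th dimension subgroup* is
$$D_n(G)=\{g\in G\mid g-1\in I^n\}.$$
It contains the $n$-th term $\gamma_n(G)$ of the lower central series.

An *N-series* is a chain of subgroups $G=G_1\supset G_2\supset\cdots$ with $[G_i,G_j]\subset G_{i+j}$. Given one, let $J_n$ be the span of the products $(g_1-1)\cdots(g_s-1)$ with $g_i\in G_{n_i}$ and $n_1+\cdots+n_s\ge n$. The $J_n$ are ideals, and $J_mJ_n\subset J_{m+n}$. If $G_{c+1}=1$, a nonzero product has all $n_i\le c$, so
$$J_n\subset I^{\lceil n/c\rceil}.\tag{1.1}$$

Our algebraic results are the following.

**Theorem 1.1.** *Let $c$ be a positive integer and $N=2^{25c}$. Then $D_N(G)\subset\gamma_{c+1}(G)$ for every group $G$.*

**Corollary 1.2.** *Every group satisfies $\bigcap_nD_n(G)=\bigcap_n\gamma_n(G)$. A nilpotent group of class $\le c$ acts faithfully on an abelian group, namely $\mathbb ZG/I^N$, stabilizing a series of length $N=2^{25c}$.* $\Box$

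**Theorem 1.3.** *Let $G$ have an N-series with $G_{c+1}=1$, and set*
$$e(c)=\prod_{p\ \mathrm{prime}}p^{\,2\lfloor (c-1)/(p-1)\rfloor}.$$
*If $g-1\in J_{c+1}$, then $g^{e(c)}=1$.*

Theorem 1.3 is a version of Sjogren's theorem for N-series.

Let $\Sigma$ be a connected oriented surface with $m$ marked interior points. An *$m$-string link* is a union of $m$ disjoint arcs properly embedded in $\Sigma\times[0,1]$, the $i$-th joining the two copies of the $i$-th point. Their isotopy classes form a monoid $\mathcal L$ under stacking. We use $C_k$-moves and $C_k$-equivalence as defined in [6] and [18].

Take a string link $L$ and disjoint balls in which a $C_{k_1}$-move, …, a $C_{k_l}$-move can be applied. For $P\subset\{1,\dots,l\}$, let $L_P$ be the result of applying the moves indexed by $P$. Following [18], let $\mathcal V(k_1,\dots,k_l)\subset\mathbb Z\mathcal L$ be generated by all the sums $\sum_P(-1)^{|P|}L_P$. The map
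$$v_{(k_1,\dots,k_l)}:\mathcal L\to\mathbb Z\mathcal L/\mathcal V(k_1,\dots,k_l)$$
is the *universal Vassiliev invariant of type* $(k_1,\dots,k_l)$.

Write $\mathcal V_n$ for $\mathcal V(1,\dots,1)$ with $n$ entries. Then $L-L'\in\mathcal V_n$ if and only if all Vassiliev invariants of order $\le n-1$, with values in arbitrary abelian groups, agree on $L$ and $L'$. For $n=k_1+\cdots+k_l$ we have
$$\mathcal V(n)\subset\mathcal V(k_1,\dots,k_l)\subset\mathcal V_n.\tag{1.2}$$
The first inclusion is [18, Theorem 1.1], whose proof takes place inside a ball. The second follows by applying the same theorem, with all entries equal to $1$, in each of the $l$ balls.

Let $\mathcal L_j$ be the submonoid of string links that are $C_j$-equivalent to the trivial one. We use the following known result. Its second part is the string link counterpart of [18, Theorem 1.2].

**Theorem 1.4.** (Habiro [6, §§5, 6])

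(1) *The quotient $\mathcal L/C_k$ is a group, and the subgroups $\mathcal L_j/C_k$ form an N-series of $\mathcal L_1/C_k$.*

(2) *The group $\mathcal V_n\cap\mathbb Z\mathcal L_1$ lies in the span of the products $(L_1-L_1')\cdots(L_s-L_s')$, where $L_i,L_i'\in\mathcal L_1$ are $C_{n_i}$-equivalent and $n_1+\cdots+n_s\ge n$.*

Let $k\ge2$, and suppose that $L-L'\in\mathcal V_n$ with $n\ge1$. Then $L$ and $L'$ are homotopic. After multiplying both by a pure braid, we may assume that they lie in $\mathcal L_1$.

Put $G=\mathcal L_1/C_k$, $c=k-1$ and $g=[L]^{-1}[L']$. The N-series of $G$ has $G_{c+1}=1$, and Theorem 1.4 (2) gives $g-1\in J_n$. If $n\ge k$, then Theorem 1.3 applies to $g$. If $n\ge2^{26k}$, then $n/c\ge2^{25c}$, so $g=1$ by (1.1) and Theorem 1.1. Together with (1.2), this proves our main topological result.

**Theorem 1.5.** *Let $L$ and $L'$ be $m$-string links in $\Sigma\times[0,1]$, let $k\ge2$, and let $n=k_1+\cdots+k_l$. Suppose that $v_{(k_1,\dots,k_l)}(L)=v_{(k_1,\dots,k_l)}(L')$.*

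(1) *If $n\ge2^{26k}$, then $L$ and $L'$ are $C_k$-equivalent.*

(2) *If $n\ge k$, then the order of $[L]^{-1}[L']$ in $\mathcal L/C_k$ divides $e(k-1)$.* $\Box$

Neither bound depends on $\Sigma$ or on $m$. Combining (1) with (1.2) gives the following.

**Corollary 1.6.** *Two string links in $\Sigma\times[0,1]$ have the same Vassiliev invariants of all orders if and only if they are $C_k$-equivalent for all $k$.* $\Box$

Now let $\Sigma$ be compact with at most one boundary component. Theorem 1.4 also holds for the monoid of homology cylinders over $\Sigma$, with $Y_k$-equivalence in place of $C_k$-equivalence and the Goussarov–Habiro filtration in place of $\mathcal V_n$; see [6, §8] and [10]. The same deduction gives the following.

**Theorem 1.7.** *Let $M$ and $M'$ be homology cylinders over $\Sigma$, and let $k\ge2$.*

(1) *If all finite type invariants of degree $<2^{26k}$ agree on $M$ and $M'$, then they are $Y_k$-equivalent.*

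(2) *If those of degree $<k$ agree, then the order of $[M]^{-1}[M']$ modulo $Y_k$-equivalence divides $e(k-1)$.* $\Box$

It remains to prove Theorems 1.1 and 1.3. In section 2 we construct the polynomial functions that we need, and in section 3 we prove both theorems. The proof of Theorem 1.3 does not use section 2.

## 2. Polynomial functions

Fix a prime $p$. A function $f$ from a group $G$ to an abelian group has *degree* $\le d$ if its linear extension vanishes on $I(G)^{d+1}$. If such a function satisfies $f(g)\ne f(1)$, then $g\notin D_{d+1}(G)$.

A surjection $\Phi\to G$ maps $I(\Phi)^n$ onto $I(G)^n$. Hence a function on $G$ has the same degree as its pull-back to $\Phi$.

**Sublemma 2.1.** *Let $\Phi$ be a free group of finite rank.*

(1) *A polynomial of total degree $\le a$ over $\mathbb Q_p$, evaluated on functions $\Phi\to\mathbb Q_p$ of degree $\le d$, is a function of degree $\le ad$.*

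(2) *Every function $\Phi\to\mathbb F_p$ of degree $\le d$ lifts to a function $\Phi\to\mathbb Z_p$ of degree $\le d$.*

**Proof.** The diagonal map sends $g-1$ to $(g-1)\otimes(g-1)+(g-1)\otimes1+1\otimes(g-1)$. It therefore sends $I^n$ into $\sum_iI^i\otimes I^{n-i}$. So the degree of a product is at most the sum of the degrees, which gives (1). By the Magnus expansion, $\mathbb Z\Phi/I^{d+1}$ is free abelian, which gives (2). $\Box$

The next lemma provides coordinates of bounded degree on a group of bounded exponent. The bound does not depend on the number of generators.

**Lemma 2.2.** *Let $P$ be a finite $p$-group of class $\le c$ whose exponent divides $q$, a power of $p$. Let $S$ be a normal subgroup of $P$. Then there are elements $g_1,\dots,g_n\in P$ and an index $t$ with the following properties.*

(1) *Each $g\in P$ is uniquely of the form $g_1^{a_1(g)}\cdots g_n^{a_n(g)}$ with $0\le a_i(g)<p$.*

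(2) *The elements $g_{t+1},\dots,g_n$ lie in $S$. Two elements of $P$ lie in the same coset of $S$ if and only if their coordinates $a_1,\dots,a_t$ agree.*

(3) *Each $a_i$, regarded as a function $P\to\mathbb F_p$, has degree $\le(cq)^2$.*

**Proof.** An N-series $(T_j)$ is called an *$N_p$-series* if $T_j^p\subset T_{pj}$ for all $j$. The Zassenhaus series
$$P_j=\prod_{ip^a\ge j}\gamma_i(P)^{p^a}$$
is one [8]. Put $w=cq$, so that $P_w=1$. Both $(P_jS)_j$ and $(P_{\lceil j/w\rceil})_j$ are $N_p$-series. Hence so is
$$T_j=P_jS\cap P_{\lceil j/w\rceil}.$$
We have $T_w=S$ and $T_{w^2}=1$.

Choose elements giving a basis of each $\mathbb F_p$-vector space $T_j/T_{j+1}$, and assign them the weight $j$. List them as $g_1,\dots,g_n$ in order of increasing weight $w_i$. Let $t$ be the number of those of weight $<w$. Then (1) and (2) hold.

We now use the theorem of Jennings and Lazard for an $N_p$-series ([7], [8]; see also [13, Chapter III]). It says that the ordered monomials
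$$(g_1-1)^{b_1}\cdots(g_n-1)^{b_n}\qquad(0\le b_i<p)$$
form a basis of $\mathbb F_pP$, and that the $d$-th power of the augmentation ideal lies in the span of those with $\sum b_iw_i\ge d$. The coefficient of the monomial $g_i-1$ in $g$ is $a_i(g)$. Thus $a_i$ has degree $\le w_i<w^2$. $\Box$

The following polynomials keep the low digits of a $p$-adic integer and improve congruences.

**Lemma 2.3.** *Let $A\ge p$ and $E\ge1$ be powers of $p$. There is a polynomial $\tau\in\mathbb Q[y]$ of degree $\le A^2E/p$, with $\tau(\mathbb Z_p)\subset\mathbb Z_p$, such that the following hold for all $y,y'\in\mathbb Z_p$.*

(1) *$\tau(y)\equiv\bar y\pmod{AE}$, where $\bar y\in\{0,\dots,A-1\}$ is the residue of $y$ modulo $A$.*

(2) *If $q\ge A$ is a power of $p$ and $y\equiv y'\pmod q$, then $\tau(y)\equiv\tau(y')\pmod{qE}$.*

**Proof.** Put
$$u_a(y)=\binom{y-a-1}{A-1},\qquad\tau(y)=\sum_{a=0}^{A-1}a\,u_a(y)^{AE/p}.$$
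We use the fact that $u\equiv u'\pmod{p^j}$ with $j\ge1$ implies $u^p\equiv u'^p\pmod{p^{j+1}}$.

By Lucas' theorem, $u_a(y)$ is congruent modulo $p$ to $1$ if $\bar y=a$, and to $0$ otherwise. Its $(AE/p)$-th power is therefore congruent to $1$ or $0$ modulo $AE$. This proves (1).

For (2), let $h\in q\mathbb Z_p$ and $0<i<A$. Then $\binom hi=\frac hi\binom{h-1}{i-1}$ is divisible by $qp/A$. By Vandermonde's identity, $u_a(y+h)\equiv u_a(y)\pmod{qp/A}$. Since $qp/A\ge p$, raising to the power $AE/p$ gives a congruence modulo $qE$. $\Box$

## 3. Lattices and cosets

Fix a prime $p$ and a positive integer $c$. Put
$$\theta(n)=\lfloor n/(p-1)\rfloor,\qquad\delta=p^{\theta(c-1)}.$$
Then $\theta(a)+\theta(b)\le\theta(a+b)$, and the $p$-adic valuation of $(n+1)!$ is at most $\theta(n)$. Also $\delta\le2^{c-1}$, and $\delta=1$ exactly when $p>c$.

Let $\mathfrak f$ be a finite dimensional nilpotent Lie algebra of class $\le c$ over $\mathbb Q_p$. We make it a group by the Campbell–Hausdorff product $x*y$. The identity is $0$, the $n$-th power of $x$ is $nx$, and $x*y*x^{-1}=\exp(\operatorname{ad}x)y$. Lazard's estimate for the denominators ([9]; [3, Chapter II, §8]) states that
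$$x*y=x+y+\sum_{n=1}^{c-1}p^{-\theta(n)}H_n(x,y),\tag{3.1}$$
where $H_n(x,y)$ is a $\mathbb Z_p$-linear combination of the elements
$$\operatorname{ad}z_1\cdots\operatorname{ad}z_{n-1}[x,y]\qquad(z_i\in\{x,y\}).$$

Let $F$ be a compact subgroup of $(\mathfrak f,*)$ that spans $\mathfrak f$, and let $R$ be an open normal subgroup of $F$. Both are stable under multiplication by $\mathbb Z_p$. Let $B_j$ be the $\mathbb Z_p$-span of the elements
$$\operatorname{ad}x_1\cdots\operatorname{ad}x_{j-1}(r)\qquad(x_i\in F,\ r\in R).\tag{3.2}$$
Put $\Lambda_R=\sum_{j\ge1}B_j$ and $\Lambda=\Lambda_F$. By the Jacobi identity, $\Lambda$ is the $\mathbb Z_p$-Lie algebra generated by $F$, and $\Lambda_R$ is its ideal generated by $R$. Both are lattices in $\mathfrak f$.

The first lemma is a quantitative form of the usual comparison between a nilpotent group and its Lie lattice; compare [16, Chapter 6].

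**Lemma 3.1.** *For every $x\in F$,*
$$x+\delta\Lambda_R\ \subset\ x*R\ \subset\ x+\delta^{-1}\Lambda_R.$$

**Proof.** The second inclusion follows from (3.1). For the first, put
$$B_j^+=\sum_{n\ge1}p^{-\theta(n)}B_{j+n}.$$
For $x\in F$ we have $[x,B_j^+]\subset B_{j+1}^+$. For $n\ge1$ and $x_1,\dots,x_n\in F$ we have
$$p^{-\theta(n)}\operatorname{ad}x_1\cdots\operatorname{ad}x_n\,(B_j+B_j^+)\subset B_j^+.\tag{3.3}$$

We claim that for each element $u$ of the form (3.2) there is $w\in R$ with $w\in u+B_j^+$. For $j=1$ take $w=u$. For $j>1$ write $u=[x,u']$, and choose $w'\in R$ with $w'\in u'+B_{j-1}^+$. Then $[x,w']\in u+B_j^+$. By (3.3),
$$z:=(x*w'*x^{-1})-w'=\sum_{n\ge0}\frac{(\operatorname{ad}x)^n}{(n+1)!}[x,w']\ \in\ u+B_j^+.$$
Put $w=(w'+z)*(-w')$. Both factors lie in $R$, and their bracket is $[w',z]$. By (3.1) and (3.3), $w\in z+B_j^+$. This proves the claim.

Let $Y$ be the set of all $y\in\mathfrak f$ such that $x+y\in x*R$ for every $x\in F$. It is closed under addition. We show by descending induction on $j\le c$ that
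$$p^{\theta(c-j)}B_j\subset Y.$$
Take $u$ and $w$ as above, $\lambda\in p^{\theta(c-j)}\mathbb Z_p$ and $x\in F$. Put $x'=x*(\lambda w)\in x*R$. By (3.1) and (3.3),
$$x'\in x+\lambda u+\lambda B_j^+.$$
Since $\theta(c-j)-\theta(n)\ge\theta(c-j-n)$, the induction hypothesis gives $\lambda B_j^+\subset Y$. (For $j=c$ we have $B_j^+=0$.) Hence
$$x+\lambda u\in x'+Y\subset x'*R=x*R.$$
So $\lambda u\in Y$, which completes the induction. It follows that $\delta\Lambda_R\subset Y$. $\Box$

**Lemma 3.2.** (1) *Let $q\ge\delta$ be a power of $p$. Then $q\Lambda$ is an open normal subgroup of $F$, and for $x\in F$,*
$$x+\delta q\Lambda\ \subset\ x*(q\Lambda)\ \subset\ x+\delta^{-1}q\Lambda.$$

(2) *Let $H=\delta^2\Lambda$. Then $H\cap R$ is an additive subgroup. Two elements of $H$ lie in the same coset of $R$ if and only if their difference lies in $H\cap R$.*

**Proof.** (1) Lemma 3.1 with $R=F$ and $x=0$ gives $q\Lambda\subset F$. By (3.1), $q\Lambda$ is closed under $*$. Conjugation by an element of $F$ is a Lie algebra automorphism preserving $F$, so it preserves $\Lambda$ and $q\Lambda$. Since $q\Lambda$ is an ideal of $\Lambda$, we have $\Lambda_{q\Lambda}=q\Lambda$. Now apply Lemma 3.1 to $q\Lambda$.

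(2) Let $u\in H$ and $r\in R$. Every bracket in (3.1) for $u*r$ contains both $u$ and $r$. Hence
$$u*r=u+r+y\qquad\text{with }y\in\delta\Lambda_R.$$
By Lemma 3.1, $r+y\in r*R=R$, so $u*r\in u+R$. By the same lemma, $u+r=(u*r)-y\in u*R$. Therefore $u*R=u+R$ for every $u\in H$. Taking $u\in H\cap R$ shows that $H\cap R$ is closed under addition, and both assertions follow. $\Box$

We apply these lemmas to the following groups. Let $\Phi$ be a free group on finitely many generators $X_i$, each with a weight in $\{1,\dots,c\}$. Let $\mathfrak f$ be the free Lie algebra over $\mathbb Q_p$ on generators $x_i$ of the same weights, modulo the terms of weight $>c$. Let
$$\ell:\Phi\to(\mathfrak f,*)$$
be the homomorphism sending $X_i$ to $x_i$, and let $F$ be the closure of its image.

By the theorem of Magnus and Witt, in the weighted form of [8], the kernel of $\ell$ is normally generated by the commutators in the $X_i$ of weight $>c$. The group $F$ is the pro-$p$ completion of the torsion-free nilpotent group $\ell(\Phi)$. Thus every finite $p$-group that is a quotient of $\Phi$, and in which these commutators vanish, has the form $F/R$ with $R$ open and normal.

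**Sublemma 3.3.** *The linear extension of $\ell$ vanishes on $I(\Phi)^{c+1}$. It also vanishes on every product $(X_{i_1}-1)\cdots(X_{i_s}-1)$ of total weight $>c$.*

**Proof.** Let $\mathcal T$ be the free associative algebra on the $x_i$, modulo the terms of weight $>c$. The map $g\mapsto\exp\ell(g)$ extends to a ring homomorphism $\mathbb Z\Phi\to\mathcal T$, which kills the elements in question. The Poincaré–Birkhoff–Witt projection onto the first symmetric power is a linear map $\mathcal T\to\mathfrak f$ sending $\exp x$ to $x$. The composite of these two maps is the linear extension of $\ell$. $\Box$

**Proof of Theorem 1.3.** A relation $g-1\in J_{c+1}$ involves finitely many elements of $G$, so we may assume that $G$ is finitely generated. In a finitely generated nilpotent group, every nontrivial element survives in a quotient of prime power order [4]. The relation passes to such a quotient with the image N-series. It therefore suffices to prove that $g^{\delta^2}=1$ when $G$ is a finite $p$-group.

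Take a generator of weight $j$ for each pair $(j,h)$ with $1\le j\le c$ and $h\in G_j$, and send it to $h$. This gives $G=F/R$ as above. By Lemma 3.1, $\ell$ induces a function
$$G\to\mathfrak f/\delta^{-1}\Lambda_R.$$
By Sublemma 3.3 its linear extension vanishes on $J_{c+1}$. So a representative $x\in F$ of $g$ lies in $\delta^{-1}\Lambda_R$. Then $\delta^2x\in\delta\Lambda_R\subset R$ by Lemma 3.1, that is, $g^{\delta^2}=1$. $\Box$

**Proof of Theorem 1.1.** Replacing $G$ by $G/\gamma_{c+1}(G)$ and reducing as in the preceding proof, we may assume that $G$ is a finite $p$-group of class $\le c$. We must show that $D_N(G)=1$. If $p>c$, this follows from Theorem 1.3 for the lower central series. So assume that $p\le c$. Then $\delta\ge p$.

It suffices to show that no element of order $p$ lies in $D_N(G)$. Write $G=F/R$ with all generators of $\Phi$ of weight $1$, and let $\omega\in\Phi$ represent an element of order $p$. We will construct a function on $G$ of degree $<N$ that takes different values at $\omega$ and at $1$. By Sublemma 3.3, the linear coordinates of $\ell$ have degree $\le c$.

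Put
$$H=\delta^2\Lambda,\qquad H'=\delta^4\Lambda.$$
By Lemma 3.2 (1), for $x\in F$ we have
$$x*H'\ \subset\ x+\delta^3\Lambda\ \subset\ x*H.\tag{3.4}$$

Since $F\subset\Lambda$, the exponent of the finite $p$-group $P=F/H'$ divides $\delta^4$. Apply Lemma 2.2 to $P$ and to the image $S$ of $R$. We regard the resulting coordinates $a_1,\dots,a_n$ as functions on $\Phi$. Modulo $p$ they have degree $\le c^2\delta^8$.

The functions $a_1,\dots,a_t$ factor through $G$. If $\ell(\omega)\notin R*H'$, one of them distinguishes $\omega$ from $1$, and we are done. From now on assume that
$$\ell(\omega)\in R*H'.\tag{3.5}$$

*Step 1. We choose representatives whose low digits are canonical.*

For $i>t$, lift $a_i\bmod p$ to a $\mathbb Z_p$-valued function by Sublemma 2.1 (2). Compose the lift with the polynomial of Lemma 2.3 for $A=p$ and $E=\delta^4$. That polynomial has degree $\le p\delta^4\le\delta^5$. We obtain functions $\alpha_i:\Phi\to\mathbb Z_p$ of degree $\le c^2\delta^{13}$ such that
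$$\alpha_i(g)\equiv a_i(g)\pmod{\delta^4}.$$
Choose $r_i\in R$ representing $g_i\in S$, and define
$$\varphi(g)=\ell(g)*(-\alpha_n(g)r_n)*\cdots*(-\alpha_{t+1}(g)r_{t+1}).$$
Then $\varphi(g)\in\ell(g)*R$.

A Campbell–Hausdorff product of any number of factors is a polynomial of degree $\le c$ in their coordinates. Hence $\varphi:\Phi\to\mathfrak f$ has degree $\le c^3\delta^{13}$.

The image of $\varphi(g)$ in $P$ is $g_1^{a_1(g)}\cdots g_t^{a_t(g)}$. It depends only on the class of $\ell(g)$ modulo $R*H'$. By (3.4),
$$\ell(g)\equiv\ell(g')\ \ \text{modulo }R*H'\quad\Longrightarrow\quad\varphi(g)-\varphi(g')\in\delta^3\Lambda.\tag{3.6}$$

*Step 2. We extract the low digits.*

By the elementary divisor theorem, there is a basis $v_1,\dots,v_d$ of $\Lambda$ such that $p^{e_1}v_1,\dots,p^{e_d}v_d$ is a basis of $\Lambda_R$. Write
$$\varphi(g)=\sum_iy_i(g)v_i,\qquad y_i(g)\in\mathbb Z_p.$$
Let $\tau$ be the polynomial of Lemma 2.3 for $A=\delta^3$ and $E=\delta^2$. It has degree $\le\delta^8$. Put
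$$\sigma(g)=\sum_i\tau(y_i(g))\,v_i.$$
Then $\sigma$ has degree $\le c^3\delta^{21}$. By Lemma 2.3 (1) and (3.4),
$$\sigma(g)\in\varphi(g)+\delta^3\Lambda\subset\varphi(g)*H.\tag{3.7}$$
In particular $\sigma(g)\in F$.

We claim that $\sigma(g)*R=\sigma(g')*R$ in each of the following cases:

(a) $g$ and $g'$ have the same image in $G$;

(b) $g=\omega$ and $g'=1$.

In both cases (3.6) applies, in case (b) because of (3.5). In both cases we also have
$$\varphi(g)-\varphi(g')\in\delta^{-1}\Lambda_R.$$
In case (a) this follows from Lemma 3.1. In case (b), both $\varphi(1)$ and $p\,\varphi(\omega)$ lie in $R\subset\Lambda_R$, and $p$ divides $\delta$.

Thus $y_i(g)-y_i(g')$ is divisible by $q_i=\max(\delta^3,\,p^{e_i}/\delta)$. By Lemma 2.3 (2), $\tau(y_i(g))-\tau(y_i(g'))$ is divisible by $\delta^2q_i$, and hence by $\delta p^{e_i}$. Therefore
$$\sigma(g)-\sigma(g')\in\delta\Lambda_R,$$
and the claim follows from Lemma 3.1.

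*Step 3. We take the remainder.*

Put
$$h(g)=\sigma(g)^{-1}*\varphi(g).$$
By (3.7), $h$ takes values in $H$. As a function from $\Phi$ to the vector space $\mathfrak f$, it has degree at most
$$c^4\delta^{21}\le2^{25(c-1)}<N.$$

Modulo $R$, the element $h(g)$ equals $\sigma(g)^{-1}*\ell(g)$. By case (a), its coset depends only on the image of $g$ in $G$. By case (b), the cosets of $h(\omega)$ and $h(1)$ are different, since $\ell(\omega)\notin R$.

By Lemma 3.2 (2), $h$ therefore induces a function from $G$ to the additive quotient $H/(H\cap R)$ that distinguishes $\omega$ from $1$. This function has degree $<N$. Hence the image of $\omega$ does not lie in $D_N(G)$. $\Box$
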